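\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{a4wide}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\Lc}{\mathcal{L}_c(\Omega)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Perforation in simple unit-regular rings]{Perforation in simple unit-regular rings \\ with applications to rank functions \\ and Steinberg algebras}
\author{Claude}
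\date{Autonomous unpublished manuscript}


\begin{abstract}
Over every countable field we construct a simple unit-regular algebra $U$, with a unique rank function, and an idempotent $p$ of smaller rank than $1-p$ such that $Up$ does not embed in $U(1-p)$. Thus $K_0$ of a simple unit-regular ring need not be strictly unperforated. The proof rests on a theorem valid over any field: adjoining an inner inverse to an element of an algebra creates no new stable inequality between finitely presented modules. It also follows that every Sylvester rank function on an algebra comes from a von Neumann regular algebra, and that the Steinberg algebra of an action of a free group embeds in a regular algebra which retains the order on the zeroth homology of the action.
\end{abstract}

\maketitle

\section{Introduction}

Actions on zero-dimensional spaces are a standard source of simple rings with many idempotents. Beuter, Gon\c{c}alves, \"Oinert and Royer \cite{BGOR} determined when a skew inverse semigroup ring over a commutative ring is simple, and recovered from this the simplicity criterion for Steinberg algebras of Hausdorff ample groupoids. Once a ring is known to be simple, the next question is how its idempotents compare. Must an idempotent of smaller rank be equivalent to a part of one of larger rank? The dynamical form of this question has recently been answered positively for amenable groups and for minimal amenable ample groupoids \cite{GlasnerLiu,ElekTimar,LiuMaWu}, and negatively for minimal actions of a free group \cite{BoldriniPrasad}.

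The ring-theoretic form is much older, and concerns von Neumann regular rings, where every finitely generated one-sided ideal is generated by an idempotent (see \cite{GoodearlBook,GoodearlSurvey}). A partially ordered abelian group is \emph{strictly unperforated} if $n\gamma>0$, for some $n\geq 1$, implies $\gamma>0$. For a simple unit-regular ring, strict unperforation of $K_0$ amounts to saying that strict inequality of all ranks implies comparison. Goodearl \cite{GoodearlTorsion} constructed simple unit-regular algebras over countable fields with torsion in $K_0$, and showed that even these are strictly unperforated. To our knowledge it has remained open whether every simple unit-regular ring is. The question is a test case for the problem of realizing refinement monoids by regular rings, in which Steinberg algebras have played a central part (see \cite{ABP}, and \cite{ABCPV} for the present state). For simple C*-algebras, perforation was discovered by Villadsen \cite{Villadsen}. His obstruction is an Euler class, and such classes disappear when a space is cut along the rank strata of a matrix, as regularity seems to demand.

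In this article we show that perforation does occur in simple unit-regular rings, even when the rank function is unique, and that it can follow any prescribed numerical semigroup (see Theorem~\ref{thm:main}). Bergman's constructions \cite{Bergman74} easily give perforated rings that are not regular. The difficulty is to keep control while inner inverses are adjoined, layer upon layer. We do not try to describe the projective modules at any stage. Instead we follow a preordered group $G(A)$, built from all finitely presented modules, which equals $K_0(A)$ when $A$ is regular. We prove that adjoining an inner inverse reflects its order (see Theorem~\ref{thm:step}).

The group $G(A)$ goes back to Schofield's work on rank functions \cite[Chapter~7]{Schofield}; see also the Malcolmson semigroups of Hung and Li \cite{HungLi}. The universal inner inverse was studied by Bergman \cite{Bergman16}, and free regular algebras by Goodearl, Menal and Moncasi \cite{GMM}, whose residual finiteness results are the precedent for Proposition~\ref{prop:approx}. Our presentations of modules are a form of Higman's linearization. The new ingredient is an Euler characteristic of such presentations, together with a minimality argument that makes it subadditive. The method only sees stable inequalities, and it does not settle the separativity problem of \cite{AGOP} for regular rings.

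The plan is the following. Section~\ref{sec:prelim} introduces $G(A)$ and the two universal constructions that we use. In Section~\ref{sec:comparison} we determine their effect on the order, and deduce that every algebra embeds in a regular one without new inequalities (see Theorem~\ref{thm:hull}). Section~\ref{sec:simple} contains the main result. In Section~\ref{sec:rank} we show that every Sylvester rank function on an algebra over a field is regular, which answers a question recorded by Jaikin-Zapirain \cite{Jaikin}. Finally, Section~\ref{sec:steinberg} returns to skew group rings and topological dynamics.

\section{Preliminaries}\label{sec:prelim}

We fix a field $k$. Algebras are non-zero, associative and unital $k$-algebras, and modules are left modules. We write f.p.\ for finitely presented, and $\N=\{0,1,2,\ldots\}$. An algebra is \emph{regular} if for each element $t$ there is an element $s$ with $tst=t$, and \emph{unit-regular} if $s$ can be chosen invertible. We use the following facts about a regular algebra $U$ (see \cite[Chapters~1, 4 and 17]{GoodearlBook}). Every f.p.\ $U$-module is projective, and its finitely generated submodules are direct summands. The group $K_0(U)$ is generated by the classes of idempotents of $U$. The algebra $U$ is unit-regular if, and only if, equivalent idempotents of $U$ have equivalent complements. If $U$ is simple, then its rank functions correspond bijectively to the states on $K_0(U)$.

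Here a \emph{state} on a preordered abelian group with an order unit is an order-preserving homomorphism to $\mathbb{R}$ taking the value $1$ on the order unit. A state on a subgroup containing the order unit, with the induced preorder, always extends to the whole group \cite{GoodearlHandelman}. A homomorphism of preordered groups \emph{reflects the order} if every element with positive image is positive.

\subsection{The ordered group of an algebra}

\begin{definition}
For an algebra $A$, let $G(A)$ be the abelian group generated by the isomorphism classes $[M]$ of f.p.\ $A$-modules, subject only to $[M\oplus N]=[M]+[N]$. Its positive cone $G(A)^+$ consists of the elements
\begin{equation}\label{eq:cone}
[M']+[M'']-[M],\qquad\text{where } M'\to M\to M''\to 0 \text{ is an exact sequence of f.p.\ modules}.
\end{equation}
\end{definition}

The cone is closed under addition, since sequences can be added. A unital homomorphism $A\to B$ induces an order-preserving map $G(A)\to G(B)$ through $B\otimes_A-$. For an idempotent $p\in M_m(A)$ we write $[p]=[A^mp]$. Note that $\Hom_A(A^mp,H)=pH^m$.

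\begin{prop}\label{prop:basic}
The following assertions hold:
\begin{enumerate}[{\rm (a)}]
\item $0\leq [M]\leq n[A]$ if $M$ has $n$ generators, so $[A]$ is an order unit;
\item if $A$ is regular, then $G(A)=K_0(A)$, with its usual positive cone;
\item $G(A\times k)=G(A)\oplus\Z$, with the product order;
\item each finite-dimensional $A$-module $H$ defines an order-preserving homomorphism $\gamma\mapsto\gamma(H)$ from $G(A)$ to $\Z$, where $[M](H)=\dim_k\Hom_A(M,H)$;
\item if $A=\varinjlim A_i$ and an element of $G(A_i)$ becomes positive in $G(A)$, then it becomes positive in some $G(A_j)$.
\end{enumerate}
\end{prop}

\begin{proof}
For (a), use the sequences $M\to0\to0\to0$ and $A^n\to M\to0\to0$. In (b) everything splits, and \eqref{eq:cone} is the class of the kernel of $M'\to M$. Assertion (c) is clear, and (d) is left exactness of $\Hom$. For (e), note that $[X]\leq[Y]$ means that there are a map $M'\to M$, with cokernel $M''$, an f.p.\ module $C$, and an isomorphism
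\begin{equation}\label{eq:iso}
Y\oplus M\oplus C\cong X\oplus M'\oplus M''\oplus C.
\end{equation}
These data are given by finitely many matrices and finitely many identities between them, so they are defined over some $A_j$.
\end{proof}

It is convenient to put \eqref{eq:iso} into a form that survives passing to quotients.

\begin{lemma}\label{lem:certificate}
Suppose that $[X]\leq[Y]$ in $G(A)$. Then there are f.p.\ modules $V$ and $W$, a homomorphism $f\colon Y\oplus V\to X\oplus V\oplus W$, and a surjective homomorphism $g\colon W\to\coker f$.
\end{lemma}

\begin{proof}
In \eqref{eq:iso} put $V=M'\oplus C$ and $W=M''$. The evident map $Y\oplus M'\oplus C\to Y\oplus M\oplus C$ has cokernel $W$, and its target is isomorphic to $X\oplus V\oplus W$.
\end{proof}

\subsection{Two universal constructions}\label{subsec:types}

We consider two ways of enlarging an algebra $A$ to an algebra $B$. In both, a $B$-module $H$ is an $A$-module together with certain $k$-subspaces $R_\alpha(H)\subseteq T_\alpha(H)$, where $T_\alpha(H)$ is $H$ or a space of columns over $H$. We also attach to each construction a preordered group $\overline{G}$, \emph{weights} $w_\alpha\in\overline{G}$, and a notion of \emph{singular} vector in $T_\alpha(M)$ for an $A$-module $M$.

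\smallskip
\noindent\emph{Type I.} Given $t\in A$, let $B$ be the algebra obtained by freely adjoining an element $s$ with $tst=t$ and $sts=s$. To make an $A$-module $H$ into a $B$-module is to choose a vector space complement $R_1(H)$ of $\ker t$ and a vector space complement $R_2(H)$ of $tH$. Indeed, $R_1(H)=\ker(1-st)$ and $R_2(H)=\ker s$, while $s$ inverts the bijection $t\colon R_1(H)\to tH$. We put
\[
T_1(M)=T_2(M)=M,\qquad \overline{G}=G(A),\qquad w_1=[A/At],\qquad w_2=[A]-[A/At].
\]
A vector $x\in T_1(M)$ is singular if $tx=0$, and $x\in T_2(M)$ is singular if $x\in tM$.

\smallskip
\noindent\emph{Type II.} Given non-zero idempotents $p\in M_m(A)$ and $q\in M_n(A)$, let $B$ be obtained by freely adjoining the entries of matrices $u=qup$ and $u'=pu'q$ with $u'u=p$ and $uu'=q$. To make $H$ into a $B$-module is to choose a $k$-linear bijection $u\colon pH^m\to qH^n$. There is a single index $\alpha=0$, and $R_0(H)$ is the graph of $u$. We put
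\[
T_0(M)=pM^m\oplus qM^n,\qquad \overline{G}=G(A)/\Z([p]-[q]),\qquad w_0=[p]=[q],
\]
where $\overline{G}$ is ordered by the image of $G(A)^+$. A vector of $T_0(M)$ is singular if one of its two components is zero.

\smallskip
In both cases $A$-linear maps send singular vectors to singular vectors, and the only singular vector in $R_\alpha(H)$ is $0$. For $x\in T_\alpha(M)$ we denote by $Ax$ the submodule of $M$ generated by the entries of $x$.

\begin{lemma}\label{lem:singular}
Let $B$ be of type I or II over $A$, and let $M$ be an f.p.\ $A$-module.
\begin{enumerate}[{\rm (a)}]
\item If $x\in T_\alpha(M)$ is singular, then $[M]\leq[M/Ax]+w_\alpha$ in $\overline{G}$.
\item Let $E_\alpha\subseteq T_\alpha(M)$ be finite-dimensional subspaces with no non-zero singular vectors. Then $M$ is an $A$-submodule of a $B$-module $H$ with $E_\alpha\subseteq R_\alpha(H)$ for all $\alpha$.
\end{enumerate}
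In particular, the map $A\to B$ is injective.
\end{lemma}

\begin{proof}
(a): For $\alpha=1$ the module $Ax$ is a quotient of $A/At$, and for $\alpha=0$ it is a quotient of $A^mp$ or of $A^nq$. For $\alpha=2$ write $x=ty$. The map $A\to M\oplus A/At$ with $1\mapsto(y,-1+At)$ has cokernel $M/Ax$. Hence $[M]+[A/At]\leq[A]+[M/Ax]$.

(b): In type I take $H=M$, and extend $E_1$ and $E_2$ to complements of $\ker t$ and $tM$. In type II, $E_0$ is the graph of a bijection between finite-dimensional subspaces of $pM^m$ and $qM^n$. Let $H$ be the direct sum of $M$ and a free module of sufficiently large infinite rank. Since $p$ and $q$ are non-zero, $pH^m$ and $qH^n$ have the same infinite dimension, so the bijection extends.

The last statement follows from (b) with $M=A$ and $E_\alpha=0$.
\end{proof}

\section{Comparison in regular extensions}\label{sec:comparison}

Until Theorem~\ref{thm:step}, $B$ is of type I or II over $A$, and inequalities between classes of $A$-modules are taken in $\overline{G}$. We shall describe an f.p.\ $B$-module by an f.p.\ $A$-module and finitely many vectors that are required to lie in the subspaces $R_\alpha$.

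\begin{definition}
Let $M$ be an f.p.\ $A$-module and, for each $\alpha$, let $\nu_\alpha\colon E_\alpha\to T_\alpha(M)$ be a linear map from a finite-dimensional vector space. Let $S$ be a $B$-module and $j\colon M\to S$ an $A$-linear map. We call $\bM=(M,E,\nu,j)$ a \emph{model of $S$} if, for every $B$-module $H$, composition with $j$ is a bijection from $\Hom_B(S,H)$ onto
\[
\{\varphi\in\Hom_A(M,H)\mid \varphi\nu_\alpha(E_\alpha)\subseteq R_\alpha(H)\text{ for all }\alpha\}.
\]
The \emph{size} of $\bM$ is $\sum_\alpha\dim E_\alpha$, and its \emph{Euler characteristic} is
\[
\chi(\bM)=[M]-\sum_\alpha(\dim E_\alpha)\,w_\alpha\in\overline{G}.
\]
\end{definition}

The definition says that $S$ is the quotient of $B\otimes_AM$ by the finitely many relations that put $\nu_\alpha(E_\alpha)$ into $R_\alpha$. In particular $j(M)$ generates $S$. An f.p.\ $A$-module $X$, with all $E_\alpha=0$, is a model of $B\otimes_AX$ with Euler characteristic $[X]$. Models can be added, and $\chi$ is additive.

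There are two elementary ways of changing a model.

\smallskip
\noindent\emph{Expansion.} In type I, choose $x\in M$. Replace $M$ by $M\oplus Az$, where $z$ is a free generator, and put $j(z)=sj(x)$. Add a basis vector to $E_1$, mapped to $z$, and a basis vector to $E_2$, mapped to $x-tz$. In type II, choose $x\in pM^m$. Replace $M$ by $M\oplus A^nq$, let $z$ be the column whose entries are the rows of $q$, and put $j(z)=uj(x)$. Add a basis vector to $E_0$, mapped to $(x,z)$. In type II we also allow the same move with $(p,u)$ and $(q,u')$ interchanged.

\smallskip
\noindent\emph{Contraction.} Choose a non-zero $\mu\in E_\alpha$ such that $\nu_\alpha(\mu)$ is singular. Replace $M$ by $M/A\nu_\alpha(\mu)$ and $E_\alpha$ by $E_\alpha/k\mu$.

\begin{lemma}\label{lem:moves}
An expansion or contraction of a model of $S$ is a model of $S$. Expansions preserve $\chi$, and contractions do not decrease $\chi$. Neither move makes the image of $M$ in $S$, or that of $E_\alpha$ in $T_\alpha(S)$, smaller.
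\end{lemma}

\begin{proof}
Let $\varphi\colon M\to H$ be as in the definition of a model. In an expansion, the new conditions have exactly one solution, namely $\varphi(z)=s\varphi(x)$ or $\varphi(z)=u\varphi(x)$. The Euler characteristic is unchanged because $w_1+w_2=[A]$ and $w_0=[p]=[q]$. In a contraction, $\varphi\nu_\alpha(\mu)$ is a singular vector of $R_\alpha(H)$, so it is zero. Hence every such $\varphi$, including $j$, factors through the new module. The inequality is Lemma~\ref{lem:singular}(a), and the last assertion is now clear.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $\bM$ be a model of $S$, and let $F\subseteq S$ and $F_\alpha\subseteq R_\alpha(S)$ be finite sets. Then $S$ has a model $\bN=(N,E,\nu,j)$ with $\chi(\bN)\geq\chi(\bM)$ such that the maps $N\to S$ and $E_\alpha\to T_\alpha(S)$ are injective, and their images contain $F$ and $F_\alpha$, respectively.
\end{lemma}

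\begin{proof}
Consider the elements of $S$ that lie in the image of the module after some finite sequence of expansions. They form an $A$-submodule containing $j(M)$. It is stable under $s$ in type I, and under the entries of $u$ and $u'$ in type II. So it equals $S$, and we may assume that $j(M)$ contains $F$ and the entries of all vectors in the $F_\alpha$.

Each $r\in F_\alpha$ can now be put into the image of $E_\alpha$ by one more expansion. If $\alpha=1$, expand at a preimage of $tr$, so that $j(z)=str=r$. If $\alpha=2$, expand at a preimage $x$ of $r$, so that $j(z)=sr=0$ and $j(x-tz)=r$. If $\alpha=0$, expand at a preimage of the first component of $r$.

Finally, contract for as long as possible. Each contraction lowers the size, so this stops at a model $\bN$ in which the $\nu_\alpha$ are injective and their images contain no non-zero singular vector. By Lemma~\ref{lem:singular}(b), some injective map $N\to H$ factors through $j$. Hence $j$ is injective. The remaining claims follow from Lemma~\ref{lem:moves}.
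\end{proof}

\begin{corollary}\label{cor:models}
Every f.p.\ $B$-module has a model. If $\bM$ is a model of the zero module, then $\chi(\bM)\leq0$.
\end{corollary}

\begin{proof}
For $S=B^l/BF$ with $F$ finite, apply Lemma~\ref{lem:lift} to the model $A^l$ of $B^l$, and then replace $N$ by $N/AF$. If $S=0$, then the model given by Lemma~\ref{lem:lift} has $N=0$ and $E_\alpha=0$.
\end{proof}

Let $\bV$ be a model of a $B$-module $V$. We say that a $B$-linear map $f\colon V\to S$ is \emph{injective on the constraints} of $\bV$ if all the composites $E_\alpha\to T_\alpha(V)\to T_\alpha(S)$ are injective.

\begin{prop}\label{prop:subadditive}
Let $\bV$ and $\bM$ be models of $V$ and $S$, and let $f\colon V\to S$ be injective on the constraints of $\bV$. Then $\coker f$ has a model $\bM'$ with
\[
\chi(\bM)\leq\chi(\bV)+\chi(\bM').
\]
\end{prop}

\begin{proof}
Write $\bV=(L,D,\nu,j)$. By Lemma~\ref{lem:lift}, $S$ has a model $\bN$ with $\chi(\bN)\geq\chi(\bM)$, given by a submodule $N\subseteq S$ containing $fj(L)$ and subspaces $E_\alpha\subseteq R_\alpha(S)$ containing $fj\nu_\alpha(D_\alpha)$. Put
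\[
N'=N/fj(L),\qquad E'_\alpha=E_\alpha/fj\nu_\alpha(D_\alpha).
\]
Since $j(L)$ generates $V$, a map $S\to H$ vanishes on $f(V)$ if, and only if, it vanishes on $fj(L)$. Hence $N'$ and the $E'_\alpha$ form a model $\bM'$ of $\coker f$. The exact sequence $L\to N\to N'\to0$ gives $[N]\leq[L]+[N']$, and the hypothesis on $f$ gives $\dim E_\alpha=\dim D_\alpha+\dim E'_\alpha$. Therefore $\chi(\bN)\leq\chi(\bV)+\chi(\bM')$.
\end{proof}

The hypothesis on $f$ cannot be dropped from this proposition. The point of the next proof is that it can always be arranged.

\begin{theorem}\label{thm:step}
Let $\gamma\in G(A)$ have positive image in $G(B)$.
\begin{enumerate}[{\rm (i)}]
\item If $B$ is of type I, then $\gamma\in G(A)^+$.
\item If $B$ is of type II, then $\gamma\in G(A)^++\Z([p]-[q])$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $\gamma=[Y]-[X]$, and put $X_B=B\otimes_AX$ and $Y_B=B\otimes_AY$. By Lemma~\ref{lem:certificate} and Corollary~\ref{cor:models}, there are $B$-modules $V$ and $W$, with models $\bV$ and $\bW$, and $B$-linear maps
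\[
f\colon Y_B\oplus V\to X_B\oplus V\oplus W,\qquad g\colon W\to\coker f,
\]
with $g$ surjective. Choose these data so that the sum of the sizes of $\bV$ and $\bW$ is as small as possible.

We claim that $f$ is injective on the constraints of $\bV=(L,D,\nu,j)$. Suppose that $fj\nu_\alpha(\mu)=0$ for some non-zero $\mu\in D_\alpha$. Let $V'$ be the quotient of $V$ by the $B$-submodule generated by the entries of $j\nu_\alpha(\mu)$. Replacing $L$ by $L/A\nu_\alpha(\mu)$ and $D_\alpha$ by $D_\alpha/k\mu$ gives a model of $V'$ of smaller size. The map $f$ factors through $Y_B\oplus V'$. Composing with the quotient map in the target, we obtain
\[
f'\colon Y_B\oplus V'\to X_B\oplus V'\oplus W.
\]
Now $\coker f'$ is a quotient of $\coker f$, so $W$ maps onto it. This contradicts minimality.

In the same way, $g$ is injective on the constraints of $\bW$. Otherwise $g$ factors through a quotient $W'$ of $W$ with a smaller model. Replacing $W$ by $W'$ in the target of $f$ replaces $\coker f$ by a quotient, and $W'$ maps onto that quotient.

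We may therefore apply Proposition~\ref{prop:subadditive} twice, first to $f$ and then to $g$. This gives a model $\bM'$ of $\coker f$ and a model $\bM''$ of $\coker g=0$ with
\[
[X]+\chi(\bV)+\chi(\bW)\leq[Y]+\chi(\bV)+\chi(\bM'),\qquad \chi(\bM')\leq\chi(\bW)+\chi(\bM'').
\]
By Corollary~\ref{cor:models}, $\chi(\bM'')\leq0$. Hence $[X]\leq[Y]$ in $\overline{G}$, which is the assertion in both cases.
\end{proof}

Since the hypothesis and the conclusion of Theorem~\ref{thm:step} have the same form, it can be iterated.

\begin{theorem}\label{thm:hull}
Every algebra $A$ over a field embeds unitally in a regular algebra $U$ such that $G(A)\to K_0(U)$ reflects the order.
\end{theorem}

\begin{proof}
Let $A'$ be obtained from $A$ by performing the construction of type I for all $t\in A$ at once. It is a direct limit of algebras obtained by finitely many such constructions. By Lemma~\ref{lem:singular}, Theorem~\ref{thm:step} and Proposition~\ref{prop:basic}(e), the map $A\to A'$ is injective and $G(A)\to G(A')$ reflects the order. The union $U$ of $A\subseteq A'\subseteq A''\subseteq\cdots$ is regular. Now use Proposition~\ref{prop:basic}(b) and (e).
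\end{proof}

\section{Perforation in simple unit-regular rings}\label{sec:simple}

To reach a simple ring we must make each non-zero idempotent full. This can be done without disturbing a given perforation if the idempotent is visible in a finite-dimensional module. We first show that our constructions retain enough such modules. For a module $L$ we write $L^*$ for its $k$-dual, which is a right module.

\begin{definition}
An algebra $A$ is \emph{finitely approximable} if the following holds. Let $L$ be an $A$-module, and let finitely many $v_i\in L$ and $\phi_j\in L^*$ satisfy a finite list of equations of the forms $\sum_ia_iv_i=0$ and $\sum_j\phi_jb_j=0$, with coefficients in $A$. Then there are a finite-dimensional $A$-module $H$ and elements $\hat v_i\in H$ and $\hat\phi_j\in H^*$ which satisfy the same equations, and for which $\hat\phi_j(\hat v_i)=\phi_j(v_i)$ for all $i,j$.
\end{definition}

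In such an algebra each $a\neq0$ acts non-trivially on some finite-dimensional module. To see this, take $L=A$, $v_1=1$, $v_2=a$, the equation $v_2=av_1$, and a functional with $\phi(a)=1$. In particular, a non-zero idempotent has non-zero class in $G(A)$.

Given finitely many vectors $v$ and functionals $\phi$ on a vector space, there is a linear idempotent $\pi$ of finite rank which \emph{fixes} them, meaning that $\pi v=v$ and $\phi\pi=\phi$. Hence $k$ is finitely approximable. By splitting modules into components one sees that a product of two finitely approximable algebras is finitely approximable.

\begin{prop}\label{prop:approx}
Let $A$ be finitely approximable, and let $B$ be of type I or II over $A$. In type II, assume that the integers $([p]-[q])(H)$, for finite-dimensional $A$-modules $H$, form a subgroup of $\Z$. Then $B$ is finitely approximable.
\end{prop}

\begin{proof}
Let $L$ be a $B$-module with vectors, functionals and equations over $B$. In type I put $P(L)=Q(L)=L$ and $\sigma=s$. In type II put $P(L)=pL^m$, $Q(L)=qL^n$ and $\sigma=u$. We add to our lists the vectors and functionals that arise when the equations are evaluated one generator at a time. We may then assume that each equation either has coefficients in $A$, or has one of the forms
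\begin{equation}\label{eq:new}
y=\sigma x,\qquad \xi=\eta\sigma.
\end{equation}
Here $x\in P(L)$, $y\in Q(L)$, $\xi\in P(L)^*$ and $\eta\in Q(L)^*$ are made up of listed vectors and functionals. In type II, membership in these spaces is expressed by equations over $A$, such as $px=x$ and $\xi p=\xi$.

Choose idempotents $\pi_1$ on $P(L)$ and $\pi_2$ on $Q(L)$, of finite rank, which fix everything occurring in \eqref{eq:new}, and which satisfy $\sigma\pi_1=\pi_2\sigma$ and, in type I, $t\pi_2=\pi_1t$. In type II this is possible because $\sigma$ is bijective. In type I, write $P(L)=tL\oplus R_2(L)$ and $Q(L)=R_1(L)\oplus\ker t$. Choose suitable idempotents on $tL$, $R_2(L)$ and $\ker t$, and carry the first of them to $R_1(L)$ by $s$.

Factor $\pi_i=\iota_i\kappa_i$ through a finite-dimensional space $D_i$, with $\kappa_i\iota_i=1$. Put $\sigma_0=\kappa_2\sigma\iota_1$ and, in type I, $t_0=\kappa_1t\iota_2$. After choosing bases, $\iota_i$ is a finite list of vectors of $L$ and $\kappa_i$ is a finite list of functionals on $L$. Regard $t_0$ and the expressions in parentheses below as arrays of scalars. Then
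\[
x=\iota_1(\kappa_1x),\qquad y=\iota_2(\kappa_2y),\qquad \xi=(\xi\iota_1)\kappa_1,\qquad \eta=(\eta\iota_2)\kappa_2
\]
are equations over $A$. So are $t\iota_2=\iota_1t_0$ and $\kappa_1t=t_0\kappa_2$ in type I, and $p\iota_1=\iota_1$, $\kappa_1p=\kappa_1$, $q\iota_2=\iota_2$ and $\kappa_2q=\kappa_2$ in type II. Apply finite approximability of $A$ to these equations, together with the given ones over $A$. We obtain a finite-dimensional $A$-module $H$. In type II the assumption allows us to add a direct summand to $H$, on which the functionals vanish, so that $\dim P(H)=\dim Q(H)$.

All pairings are preserved, so $\hat\kappa_i\hat\iota_i=1$. Thus
\[
P(H)=\hat\iota_1D_1\oplus\ker\hat\kappa_1,\qquad Q(H)=\hat\iota_2D_2\oplus\ker\hat\kappa_2.
\]
In type I the map $t\colon Q(H)\to P(H)$ respects these decompositions, and acts as $t_0$ on the first summand. Define $\hat\sigma\colon P(H)\to Q(H)$ to be $\sigma_0$ on the first summands. On the second summands, let it be any solution of $t\hat\sigma t=t$ and $\hat\sigma t\hat\sigma=\hat\sigma$ in type I, and any linear bijection in type II. This makes $H$ a $B$-module. The equations \eqref{eq:new} hold in $H$, because $\kappa_2y=\sigma_0(\kappa_1x)$ and $\xi\iota_1=(\eta\iota_2)\sigma_0$.
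\end{proof}

For the rest of this section $k$ is countable, and $\Sigma$ is a \emph{numerical semigroup}, that is, a submonoid of $\N$ with finite complement. The elements of $\N\setminus\Sigma$ are its \emph{gaps}. Fix positive generators $n_1,\ldots,n_r$ of $\Sigma$.

\begin{lemma}\label{lem:base}
There are a countable, finitely approximable algebra $A_0$, a decomposition $1=p_1+\cdots+p_r$ into orthogonal idempotents, and $\theta\in K_0(A_0)$, such that $[p_i]=n_i\theta$ for all $i$, and $j\theta$ is not positive in $G(A_0)$ for any gap $j$.
\end{lemma}

\begin{proof}
Start with $k^r$, whose minimal idempotents are the $p_i$, so that $G(k^r)=\Z^r$ with cone $\N^r$. Put $\mathbf{n}=(n_1,\ldots,n_r)$. Choose $\theta\in\Z^r$ with $\theta\cdot\mathbf{n}=1$, and a basis $\omega_1,\ldots,\omega_{r-1}$ of $\{\omega\in\Z^r\mid\omega\cdot\mathbf{n}=0\}$. Each $\omega_l$ is the difference of the classes of two non-zero idempotent matrices. Perform the corresponding constructions of type II in turn, and call the result $A_0$. Then $[p_i]=n_i\theta$ in $K_0(A_0)$.

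Just before step $l$, the dimension vectors of finite-dimensional modules are the $\mathbf{d}\in\N^r$ with $\omega_i\cdot\mathbf{d}=0$ for $i<l$. If $\mathbf{d}$ is one of them, then so is $c\mathbf{n}-\mathbf{d}$ for large $c$, and $\omega_l$ takes opposite values on these two vectors. Hence Proposition~\ref{prop:approx} applies at each step. If $j\theta$ is positive in $G(A_0)$, then repeated use of Theorem~\ref{thm:step} gives $j\theta\in\N^r+\sum_l\Z\omega_l$. Taking the product with $\mathbf{n}$ yields $j\in\Sigma$.
\end{proof}

From now on, inclusions of algebras need not preserve the identity, and $e$ denotes the identity of $A_0$. Being a difference of classes of idempotent matrices, $\theta$ defines an element of $G(A)$ for every algebra $A\supseteq A_0$. We call $A$ \emph{admissible} if it is countable and finitely approximable, and $j\theta\notin G(A)^+$ for every gap $j$. For idempotent matrices we write $p\lesssim q$ if $p=aqb$ for some matrices $a$ and $b$. The direct sum of $l$ copies of $p$ is denoted by $p^{\oplus l}$.

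\begin{prop}\label{prop:operations}
Let $A$ be admissible. Each of the following can be achieved in an admissible algebra $B\supseteq A$:
\begin{enumerate}[{\rm (a)}]
\item given $t\in A$, there is $s\in B$ with $tst=t$;
\item given idempotents $p,q\in A$ with $[p]=[q]$ in $G(A)$, they are equivalent in $B$;
\item given idempotent matrices $p,q$ over $A$ with $([q]-[p])(H)>0$ for some finite-dimensional $A$-module $H$, we have $p^{\oplus l}\lesssim q^{\oplus l}$ over $B$ for some $l\geq1$.
\end{enumerate}
\end{prop}

\begin{proof}
For (a), use the construction of type I. In (b), $p$ and $q$ are both zero or both non-zero, and in the second case we use the construction of type II. Admissibility follows from Theorem~\ref{thm:step} and Proposition~\ref{prop:approx}.

For (c), put $\omega=[q]-[p]$, and choose $l\geq1$ with $l>j\theta(H)$ for each of the finitely many gaps $j$. Let $d$ be the idempotent $(0,1)$ of $A\times k$. Let $B$ be of type II over $A\times k$, for the non-zero idempotents $p^{\oplus l}\oplus d$ and $q^{\oplus l}$. The difference of their classes is $[d]-l\omega$. It takes the value $1$ on the module $k$ and a negative value on $H$, so its values on finite-dimensional modules fill $\Z$. Hence $B$ is finitely approximable.

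Suppose that $j\theta$ is positive in $G(B)$ for a gap $j$. By Theorem~\ref{thm:step}, there is $c\in\Z$ such that $j\theta+c([d]-l\omega)$ is positive in $G(A)\oplus\Z[d]$. Thus $c\geq0$ and $j\theta-cl\omega\in G(A)^+$. Evaluating at $H$ gives $cl\,\omega(H)\leq j\theta(H)<l$, so $c=0$. Then $j\theta\in G(A)^+$, contrary to the admissibility of $A$.
\end{proof}

We can now assemble the main result.

\begin{theorem}\label{thm:main}
Let $k$ be a countable field and let $\Sigma$ be a numerical semigroup. Then there are a simple unit-regular $k$-algebra $U$, of countable dimension and with a unique rank function, and an element $\theta\in K_0(U)$ such that
\[
\{j\in\Z\mid j\theta\in K_0(U)^+\}=\Sigma.
\]
\end{theorem}

\begin{proof}
We build a chain $A_0\subseteq A_1\subseteq\cdots$ of admissible algebras, and put $U=\bigcup_neA_ne$, an algebra with identity $e$. Each $A_n$ gives rise to the countably many tasks listed below. A diagonal enumeration ensures that every task is carried out at some later step, by one application of Proposition~\ref{prop:operations} to the algebra $A_m$ reached at that point.
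\begin{enumerate}[{\rm (1)}]
\item For $t\in eA_ne$, adjoin $s$ with $tst=t$.
\item For idempotents $p,q\in eA_ne$ with $[p]=[q]$ in $G(A_n)$, make them equivalent.
\item For a non-zero idempotent $z\in eA_ne$, arrange that $e^{\oplus l}\lesssim z^{\oplus l'}$ for some $l,l'\geq1$. This is possible because some finite-dimensional $A_m$-module $H$ has $zH\neq0$, and then $(c[z]-[e])(H)>0$ for large $c$.
\item For an idempotent $z\in eA_ne$ and integers $a,b\geq1$, put $\omega=a[z]-b[e]$. Arrange that a positive multiple of $\omega$ or of $[e]-\omega$ is positive in $K_0(U)$. This is possible because some finite-dimensional $A_m$-module $H$ has $eH\neq0$, and then $\omega$ or $[e]-\omega$ takes a positive value on $H$.
\end{enumerate}
In each case the matrices that witness the new relation can be multiplied by $e$ on both sides, so the relation holds over $U$.

By (1), $U$ is regular. If $p$ and $q$ are equivalent idempotents of $U$, then $[e-p]=[e-q]$ in some $G(A_n)$, so $e-p$ and $e-q$ are equivalent by (2). Hence $U$ is unit-regular. Every non-zero ideal of $U$ contains a non-zero idempotent, and therefore contains $e$, by (3). Hence $U$ is simple.

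An inequality in $K_0(U)$ is witnessed by finitely many matrices, so it holds in some $G(A_n)$. Each $A_n$ has a finite-dimensional module with $eH\neq0$, so no negative multiple of $[e]$ is positive in $K_0(U)$. Thus $c[e]\mapsto c$ is a state on $\Z[e]$, and it extends to a state $\rho$ on $K_0(U)$.

Suppose that $\rho_1$ and $\rho_2$ are distinct states. We may assume that $\rho_1([z])<\rho_2([z])$ for an idempotent $z\in U$. Choose $a$ with $a(\rho_2([z])-\rho_1([z]))>2$, and let $b$ be the least integer greater than $a\rho_1([z])$. Then $\omega=a[z]-b[e]$ satisfies $\rho_1(\omega)<0$ and $\rho_2([e]-\omega)<0$, which contradicts (4). So the rank function is unique.

Finally, $j\theta$ is positive for $j\in\Sigma$, since $[p_i]=n_i\theta$. It is not positive for a gap $j$, since every $A_n$ is admissible. It is not positive for $j<0$, since $\rho(\theta)=1/(n_1+\cdots+n_r)>0$.
\end{proof}

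\begin{corollary}
Over every countable field there are a simple unit-regular algebra $U$, with a unique rank function, and an idempotent $p\in U$ of rank $2/5$, such that
\[
(Up)^3\cong(U(1-p))^2,
\]
but $Up$ is not isomorphic to a submodule of $U(1-p)$. In particular, $K_0(U)$ is not strictly unperforated.
\end{corollary}

\begin{proof}
Take $(n_1,n_2)=(2,3)$ and $p=p_1$. The isomorphism is the one adjoined in Lemma~\ref{lem:base}. A submodule of $U(1-p)$ isomorphic to $Up$ would be a direct summand, and then $\theta=[1-p]-[p]$ would be positive. But $2\theta=[p]>0$, and $1$ is a gap.
\end{proof}

\begin{remark}
Countability of $k$ is used only to enumerate the tasks. Over any field, Theorem~\ref{thm:hull} applied to the algebra constructed in Lemma~\ref{lem:base} gives a regular algebra with the same perforation. We do not know whether a simple unit-regular example exists over an uncountable field.
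\end{remark}

\section{An application to Sylvester rank functions}\label{sec:rank}

A \emph{Sylvester rank function} on $A$ assigns a real number $\operatorname{rk}M\geq0$ to each f.p.\ module $M$. It is required to be invariant under isomorphism and additive on direct sums, to satisfy $\operatorname{rk}A=1$, and to satisfy
\[
\operatorname{rk}M''\leq\operatorname{rk}M\leq\operatorname{rk}M'+\operatorname{rk}M''
\]
for every exact sequence $M'\to M\to M''\to0$. In other words, it is a state on $G(A)$. It is called \emph{regular} if it has the form $M\mapsto\rho([U\otimes_AM])$, for a unital homomorphism from $A$ to a regular ring $U$ and a state $\rho$ on $K_0(U)$. Schofield \cite[Chapter~7]{Schofield} proved that a Sylvester rank function on an algebra over a field, with values in $\frac1n\Z$, comes from a simple Artinian ring. The question for arbitrary real values appears in \cite{Jaikin}.

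\begin{theorem}
Every Sylvester rank function on an algebra $A$ over a field is regular. One regular algebra $U\supseteq A$ serves for all of them.
\end{theorem}

\begin{proof}
Let $U$ be as in Theorem~\ref{thm:hull}, and let $\operatorname{rk}$ be a state on $G(A)$. It is non-negative on every element whose image in $K_0(U)$ is positive. In particular, it vanishes on the kernel of $G(A)\to K_0(U)$. So it defines a state on the image, which is a subgroup containing $[U]$, and this state extends to $K_0(U)$.
\end{proof}

\begin{remark}
The ground field cannot be omitted. On $\Z/4\Z$, half the composition length is a Sylvester rank function. It is not regular, because the central nilpotent element $2$ maps to zero in every regular ring.
\end{remark}

\section{An application to Steinberg algebras}\label{sec:steinberg}

Let $\F$ be the free group on a set $I$, acting on a non-empty, compact, zero-dimensional Hausdorff space $\Omega$. Let $\Lc$ be the algebra of locally constant functions $\Omega\to k$. The skew group ring $\Lc\rtimes\F$ is the Steinberg algebra of the transformation groupoid, and by \cite{BGOR} it is simple if, and only if, that groupoid is minimal and effective.

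The homology group $H_0(\F,\Omega)$ is the quotient of $C(\Omega,\Z)$ by the subgroup generated by the functions $1_C-1_{gC}$, for $g\in\F$ and clopen $C\subseteq\Omega$. It is preordered by the classes of non-negative functions. If $U$ is an algebra containing $\Lc\rtimes\F$, then $[1_C]\mapsto[U1_C]$ defines an order-preserving map $H_0(\F,\Omega)\to K_0(U)$. The next result shows that regularity need not add any inequality to those coming from the dynamics.

\begin{theorem}
Over any field, $\Lc\rtimes\F$ embeds unitally in a regular algebra $U$ such that $H_0(\F,\Omega)\to K_0(U)$ reflects the order.
\end{theorem}

\begin{proof}
Put $A=\Lc\rtimes\F$. By Theorem~\ref{thm:hull}, it suffices to show that if $h\in C(\Omega,\Z)$ has positive class in $G(A)$, then it has positive class in $H_0(\F,\Omega)$.

Since $\F$ is free, $A$ is generated by $\Lc$ and invertible elements $u_g$, for $g\in I$, subject only to the relations $u_g1_Cu_g^{-1}=1_{gC}$. Let $\mathcal{B}$ be a finite Boolean algebra of clopen subsets of $\Omega$, and let $J\subseteq I$ be finite. Define $A_{\mathcal{B},J}$ in the same way as $A$, using only the $\mathcal{B}$-measurable functions, the elements $g\in J$, and the relations for $C\in\mathcal{B}\cap g^{-1}\mathcal{B}$. Then $A$ is the direct limit of these algebras. By Proposition~\ref{prop:basic}(e), we can choose $\mathcal{B}$ and $J$ so that $h$ is $\mathcal{B}$-measurable and has positive class in $G(A_{\mathcal{B},J})$.

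To give $u_g$ is to give, for each atom $C$ of $\mathcal{B}\cap g^{-1}\mathcal{B}$, an equivalence $u_g1_C$ between $1_C$ and $1_{gC}$. Hence $A_{\mathcal{B},J}$ is obtained from the algebra of $\mathcal{B}$-measurable functions, a finite power of $k$, by finitely many constructions of type II. By repeated use of Theorem~\ref{thm:step}, $h$ is the sum of a non-negative function and an integer combination of the functions $1_C-1_{gC}$.
\end{proof}

\end{document}
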